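\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\gep}{\varepsilon}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
\newcommand{\bH}{\mathbf H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sA}{\mathsf A}
\newcommand{\sff}{\mathsf f}
\newcommand{\sfl}{\mathsf l}
\newcommand{\jj}{\bar\jmath}
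\DeclareMathOperator{\Pois}{Pois}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\title[Sine-Liouville theory and the FZZ duality]{Sine-Liouville theory and the FZZ duality from Complex Gaussian Multiplicative Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sine-Liouville theory at level $k>2$ is the field theory whose interaction is the real part of the complex Gaussian multiplicative chaos $e^{\gamma X+i\beta Y}\dd x$, where $X$ and $Y$ are independent free fields and
$$\gamma^2=k-2,\qquad \beta^2=k.$$
Fateev, Zamolodchikov and Zamolodchikov (FZZ) conjectured that it is equivalent to Witten's two-dimensional black hole. We consider the sphere and the levels $2<k<9/4$, for which the chaos is in phase III and diverges. We construct the theory with a single counterterm, and the limit does not depend on the mollifier. We then prove the duality in the neutral sector, as an identity between measures: the function whose poles and zeros are the charges of the theory is the Cauchy transform of a stable noise controlled by a real chaos. It follows that the correlation functions are given by the formulas of the black hole model. In particular we obtain the three-point function exactly.
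\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\bbS\subset\bbR^3$ be a sphere of diameter one. We write $|x-y|$ for the distance in $\bbR^3$ and $\dd x$ for the area, so that the cap $B(x,\ell)$ has area $\pi\ell^2$ for $\ell\le1$. Given $k>2$ we set
\begin{equation}\label{param}
\gamma:=\sqrt{k-2},\qquad \beta:=\sqrt k,\qquad Q:=1/\gamma,\qquad s:=2\gamma^2 .
\end{equation}
\emph{Sine-Liouville theory} at level $k$ is the formal measure on pairs of real fields
\begin{equation}\label{formal}
\exp\Big(2\int_\bbS e^{\gamma X}\cos(\beta Y)\,\dd x-2Q\bar X-\frac1{4\pi}\int_\bbS\big(|\nabla X|^2+|\nabla Y|^2\big)\dd x\Big)DX\,DY,
\end{equation}
where $\bar X$ is the mean of $X$. The coefficient of the first integral can be turned into any non-zero real number by adding constants to $X$ and $Y$.

There are two obstacles to giving a meaning to \eqref{formal}. The interaction is the real part of a complex Gaussian multiplicative chaos (GMC) which does not converge for the parameters \eqref{param}. It also takes both signs, so that the positivity on which the construction of Liouville theory rests \cite{DKRV} is lost. We introduce the setup before discussing earlier work.

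\subsection{The fields and their mollification}

Let $h$ be the centered Gaussian field on $\bbS$ with covariance $\log(1/|x-y|)$. It is the free field with zero mean plus an independent constant of variance $1/2$. We let $\bL$ be the law of $X=h+c$ under the infinite measure $e^{-2Qc}\dd c\otimes\bbP(\dd h)$. We let $Y$ be an independent copy of $h$ plus a uniform variable on $[0,2\pi/\beta]$.

Let $\theta$ be a smooth radial probability density on $\bbR^2$ supported in the unit disc, seen as a function of the radius. Then $\theta^x_\gep(y):=\gep^{-2}\theta(|x-y|/\gep)$ is a probability density on $\bbS$. We set $X_\gep(x):=\langle X,\theta^x_\gep\rangle$ and call $K_\gep$ the covariance of $h_\gep$. For $a\in(0,2)$ the real GMC
$$M^X_a(\dd x):=\lim_{\gep\to0}e^{aX_\gep(x)-\frac{a^2}2K_\gep(x,x)}\dd x$$
has no atoms, and the mass of a non-empty open set has negative moments of all orders \cite{RV}. We write $M^X:=M^X_{2\gamma}$. The total mass of the complex GMC is
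$$\mathcal M_\gep:=\int_\bbS e^{i\beta Y_\gep(x)+\frac{\beta^2}2K_\gep(x,x)}M^X_\gamma(\dd x).$$

\subsection{The phase diagram and the counterterm}

The chaos $e^{\gamma X+i\beta Y}$ was introduced by Lacoin, Rhodes and Vargas \cite{LRV15}, with two-dimensional string theory as a motivation. It has three phases. Lacoin studied the version built from a single field in the subcritical phase I \cite{L1}, in phase III \cite{L2}, and on the boundary of the glassy phase II \cite{L3}. For $2<k<3$ we have $\gamma<1$ and $\gamma^2+\beta^2>2$, which is phase III. There the chaos diverges like $\gep^{-s/2}$, and once rescaled it converges in law to a white noise with intensity proportional to $M^X$.

Sine-Liouville theory is what remains of the exponential moments of $\mathcal M_\gep$ when this Gaussian divergence is divided out. Let $\ell_\theta:=\theta*\theta*\log(1/|\cdot|)$ on $\bbR^2$ and $\sigma^2:=\int_{\bbR^2}e^{\beta^2\ell_\theta(z)}|z|^{-\gamma^2}\dd z$. For $f$ bounded with zero mean, we integrate out $Y$ and set
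\begin{equation}\label{Zeps}
Z_\gep(X,f):=\bbE_Y\Big[e^{i\langle Y,f\rangle}\exp\big(2\re\mathcal M_\gep-\sigma^2\gep^{-s}M^X(\bbS)\big)\Big].
\end{equation}
This is a sine-Gordon model beyond its first collapse threshold, whose activity is a singular random measure. For a smooth activity the renormalization is classical, see \cite{BGN,LRV19}.

\subsection{The FZZ conjecture}

\subsubsection*{The black hole and its dual}
Witten's Euclidean black hole, or cigar \cite{W}, is a sigma model obtained as a quotient of the $\mathbb H^3$ Wess--Zumino--Witten model at level $k$. In unpublished work, Fateev, Zamolodchikov and Zamolodchikov conjectured that it has the same correlation functions as \eqref{formal}; see \cite{KKK} for an account. Fukuda and Hosomichi \cite{FH} tested this on residues of three-point functions. Hikida and Schomerus \cite{HS} derived it by formal manipulations of path integrals, starting from the Ribault--Teschner relation \cite{RT} between the $\mathbb H^3$ model and Liouville theory.

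In mathematics, Liouville theory was constructed in \cite{DKRV} and its three-point function was computed in \cite{KRV}. Guillarmou, Kupiainen and Rhodes \cite{GKR} constructed the $\mathbb H^3$ model for $k>3$ and proved the Ribault--Teschner relation. To our knowledge, \eqref{formal} had not been constructed for any $k$.

\subsubsection*{The present contribution}
We construct \eqref{formal} and prove the duality for $2<k<9/4$. This is the range $Q>2$, in which the central charge $2+6Q^2$ exceeds $26$. The duality takes the form of an explicit change of variables between two measures, and the identity of correlation functions is deduced from it.

\section{Main results}

From now on $2<k<9/4$, that is, $0<s<1/2$.

\subsection{Construction of the theory}

A \emph{dipole} is a pair $p=(x,y)\in\bbS^2$, made of a positive charge $x$ and a negative charge $y$. Its length is $r=|x-y|$, and we write $p'=(x',y')$ and $r'$ for a second dipole. We say that $p$ and $p'$ are \emph{compatible} if $|x-y'|\wedge|x'-y|>r\wedge r'$. For a collection $\Delta$ of dipoles we set
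\begin{equation}\label{defW}
\begin{split}
W(\Delta)&:=\prod_{\{p,p'\}\subset\Delta}\ind_{\{p,p'\text{ compatible}\}}\Big(\frac{|x-x'||y-y'|}{|x-y'||x'-y|}\Big)^{\beta^2},\\
U_\Delta(z)&:=\sum_{p\in\Delta}\log\frac{|z-y|}{|z-x|}.
\end{split}
\end{equation}
We define an infinite measure on dipoles, and the finite part of its mass, by
\begin{equation}\label{defA}
\begin{split}
\nu^X(\dd p)&:=r^{-\beta^2}M^X_\gamma(\dd x)M^X_\gamma(\dd y),\\
A(X)&:=\lim_{\gep=2^{-n}\to0}\Big(\nu^X(r\ge\gep)-\frac{2\pi}s\gep^{-s}M^X(\bbS)\Big).
\end{split}
\end{equation}
The law of the Poisson process with intensity $\nu$ is denoted by $\Pois(\nu)$.

\begin{theorem}\label{construction}
Let $c\in\bbR$ and $X=h+c$. Almost surely $A(X)$ exists and, under $\Pois(\nu^X)$, the lengths are summable and $W(\Delta)$ is a convergent product with finite positive expectation. For every $\theta$ and every bounded $f$ with zero mean, $Z_\gep(X,f)$ converges in probability to
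$$Z(X,f):=e^{A(X)-\frac12\Var\langle h,f\rangle}\int W(\Delta)e^{-\beta\langle U_\Delta,f\rangle}\Pois(\nu^X)(\dd\Delta).$$
\end{theorem}

The theory is thus described by the positive \emph{sine-Liouville measure}
\begin{equation}\label{defS}
\bS(\dd X,\dd\Delta):=e^{A(X)}W(\Delta)\,\bL(\dd X)\Pois(\nu^X)(\dd\Delta).
\end{equation}
Theorem \ref{construction} says nothing about integrability in $X$. This will come from the duality.

\subsection{The duality}

\subsubsection*{The $\mathbb H^3$ model below level three}
Fix $o\in\bbS$ and a stereographic coordinate $z\mapsto\zeta_z$ with $\zeta_o=\infty$, so that $|x-y|=|\zeta_x-\zeta_y||x-o||y-o|$ and $\dd x=|x-o|^4\dd^2\zeta_x$. The Cauchy kernel $T_x(z):=|x-o|^{-2}/(\zeta_z-\zeta_x)$ satisfies
\begin{equation}\label{kernel}
\begin{gathered}
|T_x(z)|=\frac{|z-o|}{|z-x||x-o|}\le\frac1{|z-x|}+\frac1{|x-o|},\\
|T_x(z)-T_x(z')|=\frac{|z-z'|}{|z-x||z'-x|}.
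\end{gathered}
\end{equation}
Sample $\phi$ from $\bL$, then a Poisson process $\Pi$ on $\bbS\times\bbC$ with intensity $\fn^\phi$, and define $F_\Pi$, where
\begin{equation}\label{defF}
\fn^\phi(\dd x,\dd w):=M^\phi(\dd x)\frac{\dd^2w}{|w|^{2+s}},\qquad F_\Pi:=1+\sum_{(x,w)\in\Pi}wT_x .
\end{equation}
We let $\bH$ be the law of $(\phi,F_\Pi)$. We let $\widehat\bH$ be the measure obtained when the constant $1$ in \eqref{defF} is replaced by $u\in\bbC$, distributed according to Lebesgue measure.

The measure $\widehat\bH$ is the $\mathbb H^3$ model. Indeed, in \cite{GKR} the first field is a multiple of $\phi$, and the second is a constant plus the Cauchy transform of a white noise whose intensity is the GMC of parameter $2/\gamma$. For $k<3$ this GMC is supercritical and has to be replaced by its atomic version \cite{BJRV}, which turns the white noise into the $s$-stable noise of \eqref{defF}. In physics this corresponds to the second screening operator, see \cite{GN}. Fixing $u=1$ is the quotient by dilations that leads to the cigar.

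\subsubsection*{The result}
For a collection of dipoles, we consider the function with poles at the positive charges and zeros at the negative ones,
$$F_\Delta(z):=\prod_{p\in\Delta}\frac{\zeta_z-\zeta_y}{\zeta_z-\zeta_x},\qquad\text{so that}\qquad\log|F_\Delta|=U_\Delta-U_\Delta(o).$$

\begin{theorem}\label{duality}
The image of $\bS$ under $(X,\Delta)\mapsto(X+\gamma\log|F_\Delta|,F_\Delta)$ is $\bH$.
\end{theorem}

In particular $X+\gamma\log|F_\Delta|$ is exactly a free field under $\bS$. In the other direction, the symmetry between the two kinds of charges yields the $SL_2(\bbC)$ symmetry of the $\mathbb H^3$ model.

\begin{corollary}\label{mobius}
For every M\"obius map $g$, the measure $\widehat\bH$ is invariant under $(\phi,F)\mapsto(\phi+\gamma\log|g'(F)|,g\circ F)$.
\end{corollary}

\subsection{Correlation functions}

The vertex operators are $\mathcal V_{j,m}=e^{2jX/\gamma+2imY/\beta}$. We take distinct points $z_1,\dots,z_N\ne o$ and real numbers with
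\begin{equation}\label{seiberg}
|m_a|<j_a<\tfrac12,\qquad \jj:=\sum_aj_a>1,\qquad\sum_am_a=0 .
\end{equation}
The inequalities $j_a<1/2$ and $\jj>1$ are the Seiberg bounds. As in \cite{DKRV}, we define correlations by mollifying the insertions. With $f_1=\sum_a\frac{2j_a}\gamma\theta^{z_a}_\eta$ and $f_2=\sum_a\frac{2m_a}\beta\theta^{z_a}_\eta$,
\begin{equation}\label{defcor}
\Big\langle\prod_a\mathcal V_{j_a,m_a}(z_a)\Big\rangle:=\lim_{\eta\to0}e^{2\sum_a(\frac{m_a^2}{\beta^2}-\frac{j_a^2}{\gamma^2})K_\eta(z_a,z_a)}\int e^{\langle X,f_1\rangle}Z(X,f_2)\bL(\dd X).
\end{equation}
We set $\sfl(x):=\Gamma(x)/\Gamma(1-x)$, $\mu:=\pi/(\gamma^4\sfl(\gamma^2))$, $q_a:=j_a+m_a\in(0,1)$, and
\begin{gather*}
\Theta:=\prod_{a<b}|z_a-z_b|^{\frac{4m_am_b}{\beta^2}-\frac{4j_aj_b}{\gamma^2}},\qquad \widehat M(\dd x):=\prod_a|x-z_a|^{-4j_a}M^h(\dd x),\\
\mathcal L(\xi):=\bbE\exp\Big(-\mu\int_\bbS\Big|\sum_a\xi_aT_x(z_a)\Big|^s\widehat M(\dd x)\Big),\qquad\xi\in\bbC^N.
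\end{gather*}

\begin{theorem}\label{correl}
Under \eqref{seiberg}, the limit \eqref{defcor} exists in $(0,\infty)$ and is equal to
\begin{equation}\label{cigar}
\frac{\pi\gamma}2\,\Theta\int_{\xi_1+\dots+\xi_N=0}\mathcal L(\xi)\prod_{a=1}^N\frac{|\xi_a|^{2q_a-2}}{\pi\,\sfl(q_a)}\ \dd^2\xi_1\cdots\dd^2\xi_{N-1}.
\end{equation}
\end{theorem}

\begin{rem}
Integrating over $|\xi|$ in \eqref{cigar} produces a Liouville correlation function with GMC parameter $2\gamma$. It has weights $2j_a/\gamma+\gamma$ at the $z_a$, and $-\gamma$ at the $N-2$ zeros of $x\mapsto\sum_a\xi_aT_x(z_a)$. Up to normalization, \eqref{cigar} is thus the cigar correlation function of \cite[(2.17), (3.1)--(3.4)]{HS}, with their prescription for small $k$ (Section 3.2.1 there). Their $j+1$ is our $j$.
\end{rem}

Let $Q_L:=\gamma+1/\gamma$ and let $\Upsilon$ be the entire function given for $0<z<Q_L$ by
$$\log\Upsilon(z)=\int_0^\infty\bigg(\Big(\frac{Q_L}2-z\Big)^2e^{-u}-\frac{\sinh^2((\frac{Q_L}2-z)\frac u2)}{\sinh(\frac{\gamma u}2)\sinh(\frac u{2\gamma})}\bigg)\frac{\dd u}u .$$

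\begin{theorem}\label{three}
Let $N=3$, $\mathsf h_a:=\frac{j_a(1-j_a)}{k-2}+\frac{m_a^2}k$ and $e_a:=\jj-2j_a$. Under \eqref{seiberg}, the correlation function equals $\mathcal C\,\mathcal W\prod_{a<b}|z_a-z_b|^{2(\mathsf h_c-\mathsf h_a-\mathsf h_b)}$, where $c$ is the third index and
\begin{gather*}
\mathcal C=\frac12\Big(\frac\gamma\pi\Big)^{2+2(\jj-1)/\gamma^2}\frac{\Upsilon'(0)}{\Upsilon((2-\jj)/\gamma)}\prod_{a=1}^3\frac{\Upsilon((1-2j_a)/\gamma)}{\Upsilon((1-e_a)/\gamma)},\\
\mathcal W=\int_{\bbC^2}\frac{|v_1-v_2|^{2e_3-2}|1-v_1|^{2e_2-2}|1-v_2|^{2e_1-2}}{|v_1|^{2q_1}|v_2|^{2q_2}}\,\dd^2v_1\dd^2v_2 .
\end{gather*}
\end{theorem}

This is the three-point function of the cigar: up to normalization, $\mathcal C$ is Teschner's structure constant \cite{T}.

\begin{rem}
The cutoff in \eqref{Zeps} is removed at fixed $X$, before integrating over $X$. We do not treat $k\ge9/4$, where the basic estimate (Lemma \ref{moments}) fails. We also leave aside operators with spin and correlations with $\sum_am_a\neq0$.
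\end{rem}

\section{The dipole gas}

This section contains the tools shared by the proofs of Theorems \ref{construction} and \ref{duality}.

\subsection{Standard facts}

By the Cameron--Martin formula, for $\Psi\ge0$ and $a\in(0,2)$,
\begin{multline}\label{CM}
\bbE\int\Psi(h,x_1,\dots,x_n)\prod_iM^h_a(\dd x_i)\\
=\int\bbE\,\Psi\Big(h-a\sum_i\log|\cdot-x_i|,x_1,\dots,x_n\Big)\prod_{i<j}|x_i-x_j|^{-a^2}\prod_i\dd x_i,
\end{multline}
and the same holds with several values of $a$.

For a diffuse measure $\fn$, let $\Exp(\fn):=\sum_{n\ge0}\fn^{\otimes n}/n!$, a measure on finite sets. If $\fn(E)<\infty$ then
\begin{equation}\label{split}
\Pois(\ind_E\fn)\le e^{-\fn(E)}\Exp(\fn),\qquad\Pois(\ind_{E^c}\fn)\le e^{\fn(E)}\Pois(\fn).
\end{equation}
The Mecke formula \cite{LP} says that if $\omega$ runs over the finite subsets of a Poisson process $\Delta$, the pairs $(\omega,\Delta\setminus\omega)$ have intensity $\Exp(\fn)\otimes\Pois(\fn)$. Hence for any measurable rule $\omega^*$ which selects a subset of a configuration,
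\begin{equation}\label{mecke}
\iint\Psi(\omega\cup\Delta')\ind_{\{\omega=\omega^*(\omega\cup\Delta')\}}\Exp(\fn)(\dd\omega)\Pois(\fn)(\dd\Delta')\le\int\Psi\,\dd\!\Pois(\fn).
\end{equation}

Let $\xi$ be a rotation invariant complex variable and $\Log$ the principal logarithm. Conditioning on $|\xi|$, we get for $0<q<1$ and $0<q'\le1$
\begin{equation}\label{rot}
\bbE|1+\xi|^{-q}\le C,\qquad\bbE\big||1+\xi|^{-s}-1\big|+\bbE|\Log(1+\xi)|\le C\,\bbE|\xi|^{q'} .
\end{equation}
Finally, for $0<q<2$,
\begin{equation}\label{riesz}
\ell^{-2}\int_{B(x,\ell)}|y-z|^{-q}\dd y\le C|x-z|^{-q}.
\end{equation}

\subsection{Energy estimates}

We fix $t$ with $s<t<\frac12\wedge2s$, and drop the superscript $X$. Let $\lambda$ be the sum of $M$ and of the first marginal of $r^t\nu$ (both marginals are the same). We set
$$V_q(z):=\int\frac{\lambda(\dd x)}{|z-x|^q},\qquad V:=V_1,\qquad\cE=\cE(X):=\int V\dd\lambda .$$
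Note that $V\ge\lambda(\bbS)$. We let $D(p,p')$ be the smallest distance between a charge of $p$ and a charge of $p'$, and $D(z,p):=|z-x|\wedge|z-y|$. For $\varphi$ bounded and supported in $[\rho,2\rho]\subset(0,1]$, we define a signed measure on $\bbS$ by
$$\sA_\varphi(g):=\int g(x)\varphi(r)\nu(\dd p)-M(g)\int\varphi(r)2\pi r^{-1-s}\dd r .$$

\begin{lemma}\label{moments}
For fixed $c$ we have $\bbE[\cE]<\infty$. If $|\varphi|\le1$ and $g$ is bounded and deterministic, then
\begin{equation}\label{varA}
\bbE[\sA_\varphi(g)^2]\le C\rho^{1-2s}\iint\frac{|g(x)g(x')|}{|x-x'|^{1+2s}}\dd x\dd x' .
\end{equation}
\end{lemma}

\begin{proof}
We can take $c=0$. As $\beta^2+\gamma^2=2+s$, the measure $\bbE[\nu\otimes\nu]$ has density $(rr')^{-2-s}\,\Xi(x,y,x',y')$, where
$$\Xi:=(|x-x'||x-y'||y-x'||y-y'|)^{-\gamma^2}\le D(p,p')^{-2s}.$$
Replacing the first $\nu$ by $M$ amounts to setting $y=x$ in $\Xi$ and deleting $r^{-2-s}\dd y$. By \eqref{riesz}, the average of $D^{-1-2s}$ over $y\in B(x,2\rho)$ and $y'\in B(x',2\rho')$ is at most $C|x-x'|^{-1-2s}$, which is integrable since $s<1/2$. Summing over dyadic scales gives $\bbE[\cE]\le C\sum_{\rho,\rho'\le1}(\rho\rho')^{t-s}<\infty$.

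The second moment in \eqref{varA} is the integral of $g(x)g(x')\varphi(r)\varphi(r')(rr')^{-2-s}$ against
$$\big[\Xi(x,y,x',y')-\Xi(x,x,x',y')\big]-\big[\Xi(x,y,x',x')-\Xi(x,x,x',x')\big].$$
Each bracket is bounded by $CrD^{-1-2s}$, and we average over $y,y'$ as before.
\end{proof}

Summing \eqref{varA} over dyadic scales shows that $A(X)$ exists almost surely and in $L^2$. It also shows the following. If $\varphi\ge0$ is bounded, equal to one on $[2,\infty)$, and $c_\varphi:=\int_0^\infty\varphi(r)2\pi r^{-1-s}\dd r$ is finite, then
\begin{equation}\label{anycut}
\int\varphi(r/\gep)\nu(\dd p)-c_\varphi\gep^{-s}M(\bbS)\longrightarrow A(X)\quad\text{in }L^2 .
\end{equation}

\begin{lemma}\label{potential}
For $q<1/2$, the quantities
$$\sup_zV_q(z)\qquad\text{and}\qquad\sup_{z,z'}\int\Big[\Big(1+\frac r{|z'-x|}\Big)\Big(1+\frac r{|z-y|}\Big)-1\Big]\nu(\dd p)$$
are bounded by a constant which depends only on an upper bound for $\cE$.
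\end{lemma}

\begin{proof}
For a cap $B$ of radius $\ell$ we have $\lambda(B)^2\le2\ell\cE$, which gives the first claim. Since $\lambda(B)\ge(2\ell)^{t-\beta^2}M_\gamma(B)^2$, we also get $M_\gamma(B)\le C\ell^b$ with $2b=\beta^2+\frac12-t>\beta^2>2$. Hence $\int_B(1+\ell/|z-x|)M_\gamma(\dd x)\le C\ell^b$ for every $z$.

Dipoles with $r\in[\rho,2\rho]$ and $|z'-x|\wedge|z-y|\le r$ lie in one of two caps of radius $4\rho$. They contribute at most $C\rho^{2b-\beta^2}$ to the integral, which is summable over dyadic $\rho$. For the other dipoles the integrand is at most $2(r/|z'-x|)^t+2(r/|z-y|)^t$, and we use the first claim.
\end{proof}

\subsection{The duality for finitely many charges}

Consider $n$ positive and $n$ negative charges whose mutual distances are distinct, which by \eqref{CM} excludes only a null set. There is exactly one way to group them into pairwise compatible dipoles: the two closest opposite charges must be paired, and one iterates. This is the stable matching, which Boursier and Serfaty use to study the two-component plasma \cite{BS}. It identifies $W(\omega)\Exp(\nu^X)(\dd\omega)$ with the neutral Coulomb gas
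\begin{equation}\label{gas}
\sum_{n\ge0}\frac1{n!^2}\Big(\frac{\Lambda_x\Lambda_y}{\Lambda}\Big)^{\beta^2}\prod_iM^X_\gamma(\dd x_i)M^X_\gamma(\dd y_i),
\end{equation}
where $\Lambda_x=\prod_{i<j}|x_i-x_j|$, $\Lambda_y=\prod_{i<j}|y_i-y_j|$ and $\Lambda=\prod_{i,j}|x_i-y_j|$. We define $\Pi_\omega=\{(x_i,w_i)\}$ by the partial fraction decomposition $F_\omega=1+\sum_iw_iT_{x_i}$.

\begin{proposition}\label{finite}
The map $(X,\omega)\mapsto(\phi,\Pi):=(X+\gamma\log|F_\omega|,\Pi_\omega)$ is almost everywhere invertible and sends
$$\bL(\dd X)W(\omega)\Exp(\nu^X)(\dd\omega)\quad\text{to}\quad\bL(\dd\phi)\Exp(\fn^\phi)(\dd\Pi).$$
Almost everywhere, $M^\phi=|F_\omega|^sM^X$ and $M^\phi_\gamma=|F_\omega|^{s/2}M^X_\gamma$.
\end{proposition}

\begin{proof}
By \eqref{gas}, \eqref{CM} and $\beta^2-\gamma^2=2$, the part of the first measure with $n$ dipoles is
\begin{equation}\label{left}
\frac1{n!^2}e^{(2\gamma n-2Q)c}\Lambda_x^2\Lambda_y^2\Lambda^{-2-s}\,\dd c\,\bbP(\dd h)\prod_i\dd x_i\dd y_i,
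\end{equation}
with $X=h+c-\gamma\sum_i\log(|\cdot-x_i||\cdot-y_i|)$. Set $U=U_\omega(o)$ and $c'=c-\gamma U$. Then $\phi=h+c'-2\gamma\sum_i\log|\cdot-x_i|$, and the exponential in \eqref{left} equals $e^{(2\gamma n-2Q)c'}e^{(ns-2)U}$.

For fixed $(x_i)$, the map $(y_j)\mapsto(w_i)$ covers almost all of $\bbC^n$ exactly $n!$ times, and $\partial\log w_i/\partial\zeta_{y_j}=1/(\zeta_{y_j}-\zeta_{x_i})$. Cauchy's determinant and the identity $|w_i|=\lim_{z\to x_i}|z-x_i||F_\omega(z)|$ give
$$\prod_i\frac{\dd^2w_i}{|w_i|^2}=e^{-2U}\frac{\Lambda_x^2\Lambda_y^2}{\Lambda^2}\prod_j\dd y_j,\qquad\prod_i|w_i|=e^{-nU}\frac\Lambda{\Lambda_x^2}.$$
So \eqref{left} is sent to
$$\frac1{n!}e^{(2\gamma n-2Q)c'}\Lambda_x^{-2s}\,\dd c'\,\bbP(\dd h)\prod_i\dd x_i\frac{\dd^2w_i}{|w_i|^{2+s}},$$
which is the second measure by \eqref{CM}. The last claim holds because $\log|F_\omega|$ is continuous off a finite set and the chaos measures have no atoms.
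\end{proof}

The Jacobian above is classical. It underlies the integral identity of \cite{BF}, and it is applied to the variables $\xi_a$ in \cite{HS}. Proposition \ref{finite} does not imply Theorem \ref{duality} directly: both sides have infinite mass for a given field, and they are renormalized with unrelated cutoffs.

\subsection{Organization of the paper}
\begin{itemize}
\item In Section \ref{secconstr} we prove Theorem \ref{construction}, using a pointwise bound on $W$.
\item In Section \ref{secdual} we prove Theorem \ref{duality}.
\item In Section \ref{seccor} we prove Corollary \ref{mobius} and Theorems \ref{correl} and \ref{three}.
\item In Appendix \ref{app} we compute the constant $\mathcal C$ from the DOZZ formula.
\end{itemize}

\subsubsection*{A comment on notation}
Constants $C$ never depend on the cutoffs $\gep,\delta,\eta$ or on the points involved. We write $\bE$ for expectations in which the Gaussian field is fixed.

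\section{Proof of Theorem \ref{construction}}\label{secconstr}

\subsection{A stability estimate}

Let $W_\gep$ be defined as $W$, with each distance $|z-z'|$ in the fraction of \eqref{defW} replaced by $e^{-K_\gep(z,z')}$. We set $\kappa(p,p'):=\ind_{\{r<r'\}}\big(1\wedge\frac r{D(p,p')}\big)$.

\begin{lemma}\label{stab}
There is a constant $C_1$ such that for every finite $\omega$ with distinct lengths,
$$W(\omega)\vee W_\gep(\omega)\le\overline W(\omega):=\exp\Big(C_1\sum_{p\in\omega}\sup_{p'\in\omega}\kappa(p,p')\Big).$$
\end{lemma}

\begin{proof}
We can assume that the dipoles are compatible. We decompose the interaction over balls, in the manner of \cite{FL}. Equip the balls $B$ of $\bbR^3$, with center $z$ and radius $\ell$, with the measure $\dd B=\frac3{4\pi}\ell^{-4}\dd z\dd\ell$. The balls of radius at most $L$ which contain two points at distance $a$ have measure $\log(L/a)+\mathrm{const}+o(1)$ as $L\to\infty$. With $q_p:=\ind_B(x)-\ind_B(y)$ we get
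$$\log W(\omega)=\frac{\beta^2}2\int I(B)\,\dd B,\qquad I(B):=\sum_pq_p^2-\Big(\sum_pq_p\Big)^2 .$$
Say that $B$ cuts $p$ if $q_p\ne0$. Suppose that it cuts $n_1$ long dipoles ($r>2\ell$) and $n_2$ short ones. By compatibility, $q_p$ has the same sign for all the long ones. Since $\sum q_p$ is an integer, $(\sum q_p)^2\ge|\sum q_p|\ge n_1-n_2$, and thus $I(B)\le2n_2$. Moreover $I(B)=0$ if $n_1+n_2\le1$.

Hence $I(B)$ is at most four times the number of short dipoles which are cut together with a longer dipole. A ball counted for $p$ has $2\ell\ge r\vee D_p$, where $D_p:=\min_{r'>r}D(p,p')$. The balls of radius at least $L$ which cut $p$ have measure at most $Cr/L$. This proves the bound for $W$.

For $W_\gep$ the same formula holds with $q_p$ replaced by $q^\gep_p:=\int_{B\cap\bbS}(\theta^x_\gep-\theta^y_\gep)$. Call the integrand $I_\gep(B)$. Replace the dipoles independently by $(\tilde x,R\tilde x)$, where $\tilde x$ has density $\theta^x_\gep$ and $R$ is the smallest rotation sending $x$ to $y$. Charges move by at most $\gep$ and lengths do not increase. As $I(B)$ has no diagonal terms, $I_\gep(B)$ is the mean of $I(B)$ for the displaced dipoles. For $\ell\ge\gep$ the argument above then applies, with the original $r$ and $D_p$ and with $4\ell$ in place of $2\ell$.

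For $\ell<\gep$ we have $|q^\gep_p|\le C(\ell/\gep)^2$. Setting apart the longest dipole with $q^\gep_p\ne0$ gives $I_\gep(B)\le C(\ell/\gep)^2\sum_{p:D_p\le4\gep}|q^\gep_p|$. We conclude with
$$\int_{\ell<\gep}(\ell/\gep)^2|q^\gep_p|\,\dd B\le C\|\theta^x_\gep-\theta^y_\gep\|_1\le C'(1\wedge r/\gep).\qedhere$$
\end{proof}

\begin{lemma}\label{integ}
If $\cE<\infty$ and $C_0>0$, then $\overline W$ has moments of all orders under $\Pois(C_0\nu)$.
\end{lemma}

\begin{proof}
Since $r\wedge r'\le(rr')^t$, and by Lemma \ref{potential} with $q\in(t,1/2)$, we have
\begin{equation}\label{pairs}
\iint\frac{r\wedge r'}{D(p,p')}\dd\nu\dd\nu\le4\cE,\qquad\sup_{p'}\int_{r<\rho}\kappa(p,p')\nu(\dd p)\le C\rho^{q-t}.
\end{equation}
Fix $b\ge1$ and condition on the dipoles with $r\ge\rho$, whose number $n$ is a Poisson variable. We have $\overline W^b\le e^{Cn}\prod_{r<\rho}(1+C\sum_{p'}\kappa(p,p'))$. In the expansion of the product, each dipole with $r<\rho$ picks at most one longer parent, so the terms are indexed by rooted forests.

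We apply the Mecke formula and integrate the leaves one by one. For small $\rho$, each leaf costs at most $1/3$ by \eqref{pairs}. In a tree whose root has $r<\rho$, the last edge costs $C\cE$. By Cayley's formula, the conditional expectation of the product is at most
$$\Big(\sum_{i\ge0}\frac{(i+1)^{i-1}}{i!\,3^i}\Big)^n\exp\Big(C\cE\sum_{i\ge2}\frac{i^{i-1}}{i!\,3^{i-2}}\Big).$$
Both series converge, and $n$ has all exponential moments.
\end{proof}

\subsection{Removing the cutoff}

Fix $X$ with $\cE<\infty$. Under $\Pois(C_0\nu)$, the sum $\sum r$ has all exponential moments, and $\sum_{\{p,p'\}}(r\wedge r')/D<\infty$ by \eqref{pairs}. If $r\wedge r'\le D/2$, the pair is compatible and the logarithm of its factor in \eqref{defW} is $O((r\wedge r')/D)$. So the product $W$ converges. It is positive with positive probability, because for small $\rho$ the dipoles with $r<\rho$ are likely to be compatible and the others may be absent. Its mean is finite by Lemmas \ref{stab} and \ref{integ}.

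Since $\log|x-y|$ has constant Laplacian off the diagonal, $K_\gep(x,y)+\log r$ is a constant of order $\gep^2$ for $r\ge2\gep$. Projecting on a tangent plane for $r<2\gep$, we get in all cases
$$e^{\beta^2K_\gep(x,y)}=(1+O(\gep^2))\,r^{-\beta^2}\varphi(r/\gep),\qquad\varphi(a):=a^{\beta^2}e^{\beta^2\ell_\theta(a)}.$$
Here $\varphi=1$ on $[2,\infty)$ and $c_\varphi=\sigma^2$. Set $\nu_\gep:=r^{\beta^2}e^{\beta^2K_\gep}\nu\le C_0\nu$ and $g:=-\int\log|\cdot-z|f(z)\dd z$. We expand the exponential in \eqref{Zeps}. Averaging over the constant in $Y$ leaves only neutral configurations, and the stable matching gives
\begin{multline*}
Z_\gep(X,f)=\exp\Big(\nu_\gep(\bbS^2)-\sigma^2\gep^{-s}M(\bbS)-\tfrac12\Var\langle h,f\rangle\Big)\\
\times\bE\Big[W_\gep(\Delta_\gep)\prod_{p\in\Delta_\gep}e^{-\beta(g_\gep(x)-g_\gep(y))}\Big],
\end{multline*}
where $\Delta_\gep$ has law $\Pois(\nu_\gep)$. The first factor has the required limit by \eqref{anycut}.

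We realize $\Delta_\gep$ and $\Delta\sim\Pois(\nu)$ as thinnings of one process $\Delta^+\sim\Pois(C_0\nu)$, in such a way that each dipole eventually belongs to $\Delta_\gep$ if and only if it belongs to $\Delta$. Then $W(\Delta_\gep)\to W(\Delta)$. Moreover $W_\gep(\Delta_\gep)=W(\Delta_\gep)$ unless some pair has $D\le2\gep$. As $\gep^t\nu_\gep\le Cr^t\nu$, this has probability at most $C\gep^{1-2t}\cE$.

Finally the $g_\gep$ are uniformly Lipschitz and converge to $g$, and $\sum_\Delta(g(x)-g(y))=\langle U_\Delta,f\rangle$. The variable inside the expectation is dominated by $\overline W(\Delta^+)\exp(C\sum_{\Delta^+}r)$, so dominated convergence concludes the proof. \qed

\section{Proof of Theorem \ref{duality}}\label{secdual}

\subsection{Reduction to two inequalities}

We work in the space of triples $(o,\phi,F)$, where $o\in\bbS$, $\phi\in H^{-2}(\bbS)$, and $F:\bbS\to\bbC^*$ has an integrable logarithm. The distance between $F$ and $F'$ is $\int|\Log(F/F')|$. For a single dipole,
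\begin{equation}\label{onedip}
F_p=1+a_pT_x\ \text{ with }\ |a_p|=r\frac{|x-o|}{|y-o|},\qquad\int|\Log F_p|\le\frac{Cr}{D(o,p)} .
\end{equation}
The inequality follows from $|\Log v|\le C(|v-1|+|v^{-1}-1|)$. With Lemma \ref{potential}, it shows that $F_\Delta$ is well defined under $\bS$.

We take $o$ uniform on $\bbS$, and the expectation $\bE$ includes the average over $o$. Let $\bS'$ and $\bH'$ be the resulting laws of $(o,X+\gamma\log|F_\Delta|,F_\Delta)$ and of $(o,\phi,F_\Pi)$.

\begin{proposition}\label{twoineq}
For every continuous $\Psi\ge0$ we have $\bS'[\Psi]\le\bH'[\Psi]$ and $\bH'[\Psi]\le\bS'[\Psi]$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{duality} from Proposition \ref{twoineq}]
The measure $\bH'$ is finite on bounded sets, so $\bS'=\bH'$. This gives the theorem for almost every $o$, hence for every $o$ by rotation invariance.
\end{proof}

The two inequalities are proved in the same way. We truncate one model, transport it by Proposition \ref{finite}, and complete the result with a Poisson process of small points of the other model. If the truncated configuration can be read off the completed one, then \eqref{mecke} gives the inequality.

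To blur the thresholds, every dipole and every point of $\Pi$ carries an independent mark $\tau$ with a smooth density supported in $[1,2]$. We set $\chi(a):=\bbP[\tau>a]$. Proposition \ref{finite} remains true with marks, each dipole giving its mark to its pole.

\subsection{The inequality $\bS'\le\bH'$}

\subsubsection*{Step 1: Completing the configuration}
Given $X$, let $\Delta\sim\Pois(\nu^X)$ and $\omega:=\{p\in\Delta:r\ge\gep\tau\}$. Let $R$ be an independent Poisson process of points $(x,v)$, with intensity $\fn^X$ restricted to $\{|v|<\gep\tau\}$. We set
$$\phi:=X+\gamma\log|F_\omega|,\qquad\Pi':=\{(x,vF_\omega(x)):(x,v)\in R\},\qquad\Pi:=\Pi_\omega\cup\Pi'.$$
As $M^\phi=|F_\omega|^sM^X$, the process $\Pi'$ is Poisson with intensity $\fn^\phi$ restricted to $\{|w|<\gep\tau|F_\omega(x)|\}$. The complement of this region has $\fn^\phi$-mass $b_\gep:=c_{1-\chi}\gep^{-s}M^X(\bbS)$.

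Let $A_\gep:=\nu^X(r\ge\gep\tau)-b_\gep$. By \eqref{split} and Proposition \ref{finite}, the law of $(\phi,\Pi_\omega,\Pi')$ weighted by $e^{A_\gep}W(\omega)$ is at most $\bL(\dd\phi)\Exp(\fn^\phi)\otimes\Pois(\fn^\phi)$. We use the selection rule
$$S^*(\Pi):=\{(x_i,w_i):|w_i|\ge\gep\tau_i|F_i|\},\qquad F_i:=1+\sum_{i'\ne i}w_{i'}T_{x_{i'}}(x_i).$$
Then \eqref{mecke} yields
\begin{equation}\label{first}
\int\bE\Big[e^{A_\gep}W(\omega)\ind_{\{S^*(\Pi)=\Pi_\omega\}}\Psi(o,\phi,F_\Pi)\Big]\bL(\dd X)\le\bH'[\Psi].
\end{equation}
As $\gep\to0$ we have $A_\gep\to A(X)$ by \eqref{anycut}, $W(\omega)\to W(\Delta)$, and $F_\omega\to F_\Delta$. By Fatou's lemma, it remains to show that $F_\Pi/F_\omega$ and the indicator in \eqref{first} tend to one in probability. We fix $X$ with $\cE<\infty$ and let constants depend on it.

\subsubsection*{Step 2: The added points are not selected}
Lemma \ref{potential} and the exponential formula for Poisson processes give
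\begin{equation}\label{ratio}
\sup_{z,z',\gep}\bE|F_\omega(z')/F_\omega(z)|\le C.
\end{equation}
We write $F_\Pi=F_\omega(1+\xi)$ with $\xi(z)=\sum_RvT_x(z)F_\omega(x)/F_\omega(z)$. This variable is rotation invariant, and $\bE|\xi(z)|\le C\gep^{1-s}V(z)$ by \eqref{kernel} and \eqref{ratio}. Hence $F_\Pi/F_\omega\to1$ by \eqref{rot}.

By the Mecke formula and \eqref{rot}, the mean number of points of $\Pi'$ in $S^*(\Pi)$ is
$$\bE\int\ind_{\{\gep\tau|1+\xi(x)|\le|v|<\gep\tau\}}\fn^X(\dd x,\dd v)\le C\gep^{-s}\int\bE|\xi(x)|M(\dd x)\le C\gep^{1-2s}.$$

\subsubsection*{Step 3: The poles of $F_\omega$ are selected}
We use the Mecke formula again, and add to $\omega$ a dipole $p=(x,y)$ with $r\ge\gep\tau$. Its pole, indexed by $i$, has $w_i=a_pF_\omega(x)$. Taking the regular part of $F_\Pi$ at $x$, we find
$$\frac{F_i}{w_i}=\frac1{a_p}+\sum_{p'\in\omega}\big(T_x(x')-T_x(y')\big)+\sum_{(x',v')\in R}v'T_{x'}(x)\Big(\frac1{a_p}+T_x(x')\Big)\frac{F_\omega(x')}{F_\omega(x)} .$$
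We have $1/|a_p|\le1/r+1/|x-o|$ and $|T_{x'}(x)T_x(x')|=|x-x'|^{-2}$. Hence $\gep|F_i/w_i|\le\gep/r+E$, where
\begin{multline*}
E:=\frac\gep{|x-o|}+\sum_{p'\in\omega}\frac{2\gep}{D(x,p')}\\
+\sum_{(x',v')\in R}\bigg(\Big(1+\frac\gep{|x-o|}\Big)|v'T_{x'}(x)|+\frac{\gep|v'|}{|x-x'|^2}\bigg)\Big|\frac{F_\omega(x')}{F_\omega(x)}\Big| .
\end{multline*}
To bound $1\wedge E$ we may assume $\gep\le|x-o|$ in the last sum, and we apply $1\wedge b\le\sqrt b$ to the terms containing $|x-x'|^{-2}$. As $s<1/2$, \eqref{ratio} gives $\bE[1\wedge E]\le C\gep^{1-t}V(x)$.

If the pole is not selected, then $1/\tau\in[\gep/r,\gep/r+E]$, and $E$ does not depend on $\tau$. So the mean number of poles which are not selected is at most
$$C\gep^{1-t}\int_{r\ge\gep}V(x)\nu(\dd p)\le C\gep^{1-2t}.$$
This tends to zero, and the first inequality is proved. \qed

\subsection{The inequality $\bH'\le\bS'$}

Here $\nu$, $M$, $\lambda$, $V_q$, $\cE$ and $\sA_\varphi$ refer to the field $\phi$.

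\subsubsection*{Step 1: Completing the configuration}
Given $\phi$, let $\Pi\sim\Pois(\fn^\phi)$ and set
$$S:=\{(x,w)\in\Pi:|w|\ge\delta\tau\},\qquad F:=1+\sum_SwT_x,\qquad X:=\phi-\gamma\log|F| .$$
Let $\omega$ be the stable matching of the poles and zeros of $F$. Given these, let $\Delta'$ be Poisson with intensity
$$\nu':=\ind_{\{r|F(x)|<\delta\tau\}}\nu^X=\ind_{\{r|F(x)|<\delta\tau\}}|F(x)F(y)|^{-s/2}\nu,$$
and set $\Delta:=\omega\cup\Delta'$. Define
$$A':=\nu^X(r|F(x)|\ge\delta\tau)-\fn^\phi(|w|\ge\delta\tau),$$
which is finite by Step 5 below. By \eqref{split} and Proposition \ref{finite}, the law of $(X,\omega,\Delta')$ is at most $e^{A'}W(\omega)\bL(\dd X)\Exp(\nu^X)\otimes\Pois(\nu^X)$. With the rule
$$\omega^*(\Delta):=\{p\in\Delta:|a_pF_{\Delta\setminus p}(x)|\ge\delta\tau\},$$
we deduce from \eqref{mecke} that
\begin{equation}\label{second}
\int\bE\Big[e^{A(X)-A'}\frac{W(\Delta)}{W(\omega)}\ind_{\{\omega^*(\Delta)=\omega\}}\Psi\big(o,\phi+\gamma\log|F_{\Delta'}|,FF_{\Delta'}\big)\Big]\bL(\dd\phi)\le\bS'[\Psi].
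\end{equation}
By Fatou's lemma, it suffices to show that as $\delta\to0$ the first three factors tend to one, $F_{\Delta'}\to1$ and $F\to F_\Pi$, all in probability for fixed $c$.

\subsubsection*{Step 2: Moment bounds}
Let $0\le q<s$, and let $q_i\ge0$ have sum smaller than one. Then
\begin{equation}\label{neg}
\bE\Big[|F(z)|^q\prod_i|F(z_i)|^{-q_i}\ \Big|\ o\Big]\le C .
\end{equation}
To see this, condition on everything except the phases of the $w$. Each $F(z_i)-1$ is then rotation invariant, so \eqref{rot} and H\"older's inequality control the product. Moreover $|F(z)|\le1+\sum_\Pi|wT_x(z)|$, and this sum is a positive $s$-stable variable whose scale is bounded by Lemma \ref{potential}. When $q=0$, the constant does not depend on $\phi$, and the bound survives the addition to $S$ of a point with uniform phase.

In particular $\bE[\cE(X)]\le C\cE$. Also $F\to F_\Pi$, because \eqref{rot} and \eqref{neg} give
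$$\bE|\Log(F_\Pi/F)(z)|\le C\,\bE|F_\Pi(z)-F(z)|^t\le C\delta^{t-s}\sup V_t.$$

\begin{lemma}\label{incr}
For $a\in(s,1]$ and any deterministic $\psi\ge0$,
$$\bE\Big[|F(z)|^{-s}\sum_{(x,w)\in S}1\wedge\frac{|w|\psi(x)}{|F(z)|}\Big]\le C\int\psi(x)^a|z-x|^{a-s}M(\dd x),$$
with $C$ independent of $\phi$.
\end{lemma}

\begin{proof}
We apply the Mecke formula, drop the constraint $|w|\ge\delta\tau$ on the added point, use $1\wedge b\le b^a$, and set $v=wT_x(z)$. This gives the bound
$$\bE\int\psi(x)^a|T_x(z)|^{s-a}\int_\bbC|v|^{a-2-s}|F(z)+v|^{-s-a}\dd^2v\,M(\dd x).$$
The inner integral converges and equals $C|F(z)|^{-2s}$, which is handled by \eqref{neg}. Finally $|T_x(z)|^{s-a}\le(|z-x|/|z-o|)^{a-s}$, and we average over $o$.
\end{proof}

Let $J(z,z')$ be the sum of $|F(z)|^{-s}(1\wedge|F(z')/F(z)-1|)$ and of the same expression with $z$ and $z'$ exchanged. Taking $\psi(x)=|T_x(z)-T_x(z')|$, which is deterministic by \eqref{kernel}, we obtain
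\begin{equation}\label{J}
\bE J(z,z')\le C|z-z'|^a\big(V_{a+s}(z)+V_{a+s}(z')\big),\qquad a\in\{1-s,1\}.
\end{equation}

\subsubsection*{Step 3: The ratio $W(\Delta)/W(\omega)$}
On the support of $\nu'$ we have $r\le2\delta/|F(x)|$. We apply this to a factor $r^{1/2-t}$ or $r^{1-t}$, and use \eqref{neg} with total exponent $1-2t+2s$ or $1-t+s$. We get
\begin{equation}\label{small}
\bE\iint\frac{\sqrt{rr'}}{D(p,p')}\dd\nu'\dd\nu'\le C\delta^{1-2t}\cE,\qquad
\bE\Big[\int\frac{r\,\nu'(\dd p)}{D(z,p)}\ \Big|\ o\Big]\le C\delta^{1-t}V(z).
\end{equation}
The first bound gives $W(\Delta')\to1$. The second, with $z=o$, gives $F_{\Delta'}\to1$ by \eqref{onedip}, and $\max_{\Delta'}r\to0$. With the Mecke formula it also gives
$$\bE\sum_{(x_i,w_i)\in S}\ \sum_{p\in\Delta'}\frac r{D(x_i,p)}\le C\delta^{1-s-t}\cE .$$
So with high probability no $p\in\Delta'$ has a pole of $F$ in $B(x,4r)$.

Next, \eqref{J} with $a=1-s$ shows that for every $\rho$, uniformly in $\delta$,
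\begin{equation}\label{field}
\bE\sum_{p\in\Delta',\,r\le\rho}1\wedge\Big|\frac{F(y)}{F(x)}-1\Big|\le C\int_{r\le\rho}r^{1-s}V(x)\nu(\dd p)\le C\rho^{1-s-t}\cE .
\end{equation}
Since $\max_{\Delta'}r\to0$, it follows that $\sum_{\Delta'}|F(y)/F(x)-1|\to0$.

Consider now a dipole with $|F(y)|\ge|F(x)|/2$, no pole in $B(x,4r)$, and a zero of $F$ in $B(x,2r)$. By \eqref{kernel} it satisfies $\sum_S|w_i|\psi(x_i)\ge|F(x)|$ with $\psi=4r|x-\cdot|^{-2}$. By Lemma \ref{incr} with $a=1-s$, the mean number of such dipoles in $\Delta'$ with $r\le\rho$ obeys the bound \eqref{field} as well.

Hence with high probability no $p\in\Delta'$ has a charge of $\omega$ in $B(x,2r)$. All the dipoles of $\Delta'$ are then compatible with those of $\omega$, and
$$\frac{W(\Delta)}{W(\omega)}=W(\Delta')\prod_{p\in\Delta'}\Big|\frac{F(y)}{F(x)}\Big|^{\beta^2}\longrightarrow1 .$$

\subsubsection*{Step 4: Recovering $\omega$}
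The dipole of $\omega$ with pole $(x,w)\in S$ is missed by $\omega^*$ when $|wF_{\Delta'}(x)|<\delta\tau\le|w|$. We apply the Mecke formula to this pole and integrate over its mark. This gives a factor at most
$$C\ind_{\{|w|\ge\delta\}}\big|\log|F_{\Delta'}(x)|\big|\le C\ind_{\{|w|\ge\delta\}}\sum_{p'\in\Delta'}\Big(\frac{r'}{D(x,p')}+\frac{r'}{D(o,p')}\Big).$$
By \eqref{small}, the mean number of missed dipoles is at most $C\delta^{1-s-t}\cE$.

If a dipole $p\in\Delta'$ is selected, then $b<\tau\le bG$, where $b:=r|F(x)|/\delta$ and
$$G:=\Big(1+\frac r{|y-o|}\Big)\prod_{p'\in\Delta'\setminus p}\Big(1+\frac{r'}{|x-x'|}\Big)\Big(1+\frac{r'}{|o-y'|}\Big).$$
By Step 2 we may work on the event $\{\cE(X)\le K\}$ for a fixed large $K$. By Step 3 we need only count dipoles with $|F(y)|\ge|F(x)|/2$. We apply the Mecke formula to $\Delta'$. Integrating over the mark of $p$ gives a factor at most $Cb^t(G-1)\ind_{\{b\le2\}}$. By Lemma \ref{potential} for the field $X$, the mean of $G-1$ over $\Delta'$ is at most
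$$C_K\Big(\frac r{|y-o|}+\int\frac{r'\,\nu'(\dd p')}{|x-x'||o-y'|}\Big).$$
We bound $r$ by $(2\delta/|F(x)|)^{1-t}$ and $r'$ by $r'^t(2\delta/|F(x')|)^{1-t}$. We also have $b^t\nu^X\le C\delta^{-t}|F(x)|^{t-s}r^t\nu$ on the dipoles we count. As $t-s<s$, \eqref{neg} applies, and after averaging over $o$ the mean number of selected dipoles is at most $C(K,\phi)\delta^{1-2t}$. Thus $\omega^*(\Delta)=\omega$ with high probability.

\subsubsection*{Step 5: Comparing the counterterms}
Since $M=|F|^sM^X$, we have
$$\fn^\phi(|w|\ge\delta\tau)=\int\!\!\int_0^\infty\big(1-\chi(r|F(x)|/\delta)\big)2\pi r^{-1-s}\dd r\,M^X(\dd x).$$
The law of $X$ is absolutely continuous with respect to $\bL$ by Proposition \ref{finite}, so \eqref{defA} applies. It gives $A(X)-A'=\sum_{\rho\in2^{\mathbb Z}}B_\rho$, with
\begin{multline*}
B_\rho:=\int_{\rho\le r<2\rho}\chi\Big(\frac{r|F(x)|}\delta\Big)|F(x)F(y)|^{-s/2}\nu(\dd p)\\
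-\int\!\!\int_\rho^{2\rho}\chi\Big(\frac{r|F(x)|}\delta\Big)|F(x)|^{-s}\,2\pi r^{-1-s}\dd r\,M(\dd x).
\end{multline*}
For fixed $\rho_0$, the sum over $\rho\ge\rho_0$ tends to zero with $\delta$, by \eqref{neg} and $\chi(a)\le(2/a)^s$. It is therefore enough to prove that for $\rho\le1/2$, uniformly in $\delta$,
\begin{equation}\label{Brho}
\bbE\,\bE|B_\rho|\le C\rho^{1/2-s}.
\end{equation}

Replacing $|F(x)F(y)|^{-s/2}$ by $|F(x)|^{-s}$ changes the integrand by at most $CJ(x,y)$. By \eqref{J} this costs $C\rho^{1-s-t}\cE$, which is acceptable as $t<1/2$. We then separate the variables $r$ and $x$ by writing, for $r\in[\rho,2\rho]$,
$$\chi(rb)=\chi(\rho b)+\int_\rho^{2\rho}\ind_{\{r>u\}}\,ub\,\chi'(ub)\frac{\dd u}u .$$
What remains of $B_\rho$ is a mixture, of total weight at most two, of terms $\sA_\varphi(g)$. Here $\varphi$ is the indicator of a deterministic interval, and $g=|F|^{-s}\Phi(\log|F|)$ with $\Phi$ bounded and Lipschitz, uniformly in all parameters. Hence $\bE|g(z)|\le C$ and $|g(z)-g(z')|\le CJ(z,z')$.

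As $g$ is not independent of $\phi$, we cannot apply \eqref{varA} directly. Let $P_\ell$ be the average over caps of radius $\ell$. These operators are symmetric, they commute, and $P_1$ is the mean over $\bbS$. Summing over dyadic $\ell$,
$$g=(g-P_\rho^2g)+\sum_{\rho\le\ell<1}(P_\ell+P_{2\ell})(P_\ell-P_{2\ell})g+P_1g .$$
For the first term we use $|\sA_\varphi|\le C\rho^{-t}\lambda$, \eqref{J} with $a=1-s$, and \eqref{riesz}. In the sum we move $P_\ell+P_{2\ell}$ onto $\sA_\varphi$, and use \eqref{J} with $a=1$ and the Cauchy--Schwarz inequality. This yields
$$\bE|\sA_\varphi(g)|\le C\rho^{1-s-t}\cE+C\sum_{\rho\le\ell\le1}\ell\,\|P_\ell\sA_\varphi\|_2\|V_{1+s}\|_2+C|\sA_\varphi(1)| .$$
Now $\|V_{1+s}\|_2^2\le C\iint|x-x'|^{-2s}\dd\lambda\dd\lambda\le C\cE$, and $\bbE\|P_\ell\sA_\varphi\|_2^2\le C\rho^{1-2s}\ell^{-1-2s}$ by \eqref{varA}. So the term of index $\ell$ has mean at most $C(\rho\ell)^{1/2-s}$. With Lemma \ref{moments} for the two other terms, this proves \eqref{Brho} and the second inequality. \qed

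\section{Proof of the formulas for correlation functions}\label{seccor}

\subsection{Proof of Corollary \ref{mobius}}

Under $\widehat\bH$ and for fixed $u$, the pair $(\phi-\gamma\log|u|,F/u)$ has law $|u|^{-2}\bH$. By Theorem \ref{duality}, the law of $(\phi-\gamma\log|F|,F)$ is therefore that of $(X,uF_\Delta)$ under $\bS\otimes|u|^{-2}\dd^2u$. The latter measure is invariant under the exchange of positive and negative charges together with $u\mapsto1/u$. This is the claim for $g(v)=1/v$. It is clear for translations, and these maps generate the M\"obius group. \qed

\subsection{Proof of Theorem \ref{correl}}

Let $\sff:=\sum wT_x$, the sum being over a Poisson process with intensity $\widehat M(\dd x)|w|^{-2-s}\dd^2w$. Recall that $|x-z_a|^{-2\gamma\alpha}$ is almost surely $M^h$-integrable when $\alpha<Q_L$ \cite{DKRV}. Since $j_a<1/2$, the function $|x-z_a|^{-s}$ is $\widehat M$-integrable, and $\sff(z_a)$ is well defined. As $\int(1-\cos(2\re w))|w|^{-2-s}\dd^2w=\mu$, we have
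$$\mathcal L(\xi)=\bbE\exp\Big(2i\re\sum_a\xi_a\sff(z_a)\Big).$$

Let $\widehat M_\eta$ be defined as $\widehat M$, with $\log|x-z_a|$ mollified by $\theta^{z_a}_\eta$. Its density $b_\eta$ with respect to $\widehat M$ is bounded and tends to one. Set $\sff_\eta:=\sum b_\eta(x)^{1/s}wT_x$. We apply Theorem \ref{duality} and the Cameron--Martin formula in \eqref{defcor}. For fixed $c$, this replaces $F$ by $1+e^{c/\gamma}\sff_\eta$, with weight $e^{2(\jj-1)c/\gamma}\dd c$. Setting $|u|=e^{-c/\gamma}$ and using rotation invariance, the expression under the limit in \eqref{defcor} becomes
\begin{equation}\label{eta}
(1+o(1))\frac{\gamma\Theta}{2\pi}\,\bbE\int_\bbC\exp\Big(-2\sum_aq_a\big\langle\log|u+\sff_\eta|,\theta^{z_a}_\eta\big\rangle\Big)\dd^2u .
\end{equation}
We show that the last factor converges to $\mathcal I:=\bbE\int\prod_a|u+\sff(z_a)|^{-2q_a}\dd^2u$.

Let $z^\eta_a$ be independent points with densities $\theta^{z_a}_\eta$. Given $h$ and these points, $\sff_\eta(z^\eta_a)-\sff(z_a)$ is $s$-stable. The $s$-th power of its scale is a multiple of $\int|b_\eta^{1/s}T_x(z^\eta_a)-T_x(z_a)|^s\widehat M(\dd x)$, whose mean over $z^\eta_a$ tends to zero by \eqref{riesz} and dominated convergence. So $\sff_\eta(z^\eta_a)\to\sff(z_a)$ in probability. Given $h$ and $u\ne0$, the small positive and negative moments of $|u+\sff_\eta(z^\eta_a)|$ are bounded, the latter by \eqref{rot}. Hence
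\begin{equation}\label{logconv}
\big\langle\log|u+\sff_\eta|,\theta^{z_a}_\eta\big\rangle\to\log|u+\sff(z_a)|\quad\text{in probability},
\end{equation}
and Fatou's lemma gives the lower bound $\mathcal I$.

By Jensen's inequality, an upper bound is $\mathcal I_\eta:=\bbE\int\prod_a|u+\sff_\eta(z^\eta_a)|^{-2q_a}\dd^2u$. We use the Fourier representation
\begin{equation}\label{fourier}
|v|^{-2q}=\frac1{\pi\sfl(q)}\int_\bbC e^{2i\re(\xi v)}|\xi|^{2q-2}\dd^2\xi,\qquad0<q<1 .
\end{equation}
Its use is justified by writing $|v|^{-2q}$ as a positive mixture of Gaussians and applying Tonelli's theorem, since our characteristic functions are positive. It gives
$$\mathcal I=\pi^2\int_{\sum\xi_a=0}\mathcal L(\xi)\prod_a\frac{|\xi_a|^{2q_a-2}}{\pi\sfl(q_a)}\,\dd^2\xi_1\cdots\dd^2\xi_{N-1}.$$
The same formula holds for $\mathcal I_\eta$, with the characteristic function $\mathcal L_\eta$ of $(\sff_\eta(z^\eta_a))_a$, which converges to $\mathcal L$.

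If $|\xi_a|$ is the largest coordinate and $\eta$ is small, then $|\sum_b\xi_bT_x(z^\eta_b)|\ge|\xi|$ on a fixed small annulus around $z_a$. The negative moments of $M^h$ thus give
\begin{equation}\label{decay}
\mathcal L_\eta(\xi)\le C_n(1+|\xi|)^{-n}\qquad\text{for all }n.
\end{equation}
The weight $\prod_a|\xi_a|^{2q_a-2}$ is locally integrable on $\{\sum\xi_a=0\}$, away from the origin because $q_a>0$, and at the origin because $\jj>1$. Dominated convergence gives $\mathcal I_\eta\to\mathcal I\in(0,\infty)$. The correlation function is therefore $\frac\gamma{2\pi}\Theta\mathcal I$, which is \eqref{cigar}. \qed

\subsection{Proof of Theorem \ref{three}}

Here $1<\jj<3/2$ and $0<e_a<1$. We define a measure on $\bbC^3$ by
$$\cH[\Psi]:=\int_0^\infty\ell^{2\jj-3}\int_\bbC\bbE\,\Psi\big((u+\ell\,\sff(z_a))_a\big)\,\dd^2u\,\dd\ell,$$
and $\cH_\eta$ in the same way with $\sff_\eta(z^\eta_a)$. Let $\Psi\ge0$ be continuous with compact support. By \eqref{decay}, the difference $\sff_\eta(z^\eta_1)-\sff_\eta(z^\eta_2)$ has a uniformly bounded density, so the inner integral is at most $C(1\wedge\ell^{-2})$. Hence $\cH_\eta[\Psi]\to\cH[\Psi]<\infty$. For the same reason $\cH$ is carried by triples of distinct points.

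Up to a constant factor, $\cH_\eta[\Psi]$ is the integral of $e^{\langle\phi,f_1\rangle}\Psi((F(z^\eta_a))_a)$ under $\widehat\bH$. We apply Corollary \ref{mobius} with $g(v)=1/v$, and then \eqref{logconv} and Fatou's lemma. We get
$$\cH[\Psi]\ge\int\Psi(1/v_1,1/v_2,1/v_3)\prod_a|v_a|^{-4j_a}\,\cH(\dd v).$$
The transformation of $\cH$ on the right is an increasing involution, so equality holds. Also, $\cH$ is translation invariant. The measure
$$\varrho(v)\,\dd v,\qquad\varrho(v):=\prod_{a<b}|v_a-v_b|^{2e_c-2},$$
has the same two properties. Hence $\varrho(v)^{-1}\prod_{a<b}|v_a-v_b|^{-2}\cH(\dd v)$ is invariant under the M\"obius group. This group acts simply transitively on distinct triples, so uniqueness of Haar measure gives $\cH=C_0\,\varrho(v)\dd v$ for some $C_0$.

Take $\psi\ge0$ with $\int_0^\infty\psi(\ell)\dd\ell/\ell=1$, and integrate $\psi(|v_3|)\prod_a|v_a|^{-2q_a}$ against $\cH$. The definition of $\cH$ gives $\mathcal I$, while its density gives $2\pi C_0\mathcal W$. So the correlation function is $\gamma\Theta C_0\mathcal W$.

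To find $C_0$ we integrate out $v_3$. By the definition of $\cH$, the marginal of $(v_1,v_2)$ has density $\frac1{2\pi}\bbE|\sff(z_1)-\sff(z_2)|^{2-2\jj}\,|v_1-v_2|^{2\jj-4}$. We compare this with the complex beta integral
$$\int_\bbC|v|^{2e_1-2}|1-v|^{2e_2-2}\dd^2v=\pi\,\sfl(e_1)\sfl(e_2)\sfl(1-2j_3),$$
which converges as $e_1+e_2=2j_3<1$. We obtain
\begin{equation}\label{C0}
C_0=\frac{\sfl(2j_3)}{2\pi^2\,\sfl(e_1)\sfl(e_2)}\,\bbE|\sff(z_1)-\sff(z_2)|^{2-2\jj}.
\end{equation}
This expectation is evaluated in Appendix \ref{app}, which completes the proof. \qed

\appendix
\section{The value of the structure constant}\label{app}

We use the DOZZ formula, proved by Kupiainen, Rhodes and Vargas. Their field has zero mean on the equator. Subtracting that mean from $h$ and applying the Cameron--Martin formula turns their statement, with GMC parameter $2\gamma$, into the following one.

\begin{theorema}[\cite{KRV}]\label{dozz}
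Let $\alpha_1,\alpha_2,\alpha_3<Q_L$ have sum $\bar\alpha>2Q_L$. Set $n=(\bar\alpha-2Q_L)/(2\gamma)$ and $d_a=\frac{\alpha_a}2(Q_L-\frac{\alpha_a}2)$. Then
\begin{multline*}
\frac{\Gamma(n)}\gamma\,\bbE\Big[\Big(\int\prod_a|x-z_a|^{-2\gamma\alpha_a}M^h(\dd x)\Big)^{-n}\Big]
=\prod_{a<b}|z_a-z_b|^{\alpha_a\alpha_b+2(d_c-d_a-d_b)}\\
\times\big(\pi\,\sfl(\gamma^2)\gamma^{2-2\gamma^2}\big)^{-n}\frac{\Upsilon'(0)}{\Upsilon(\frac{\bar\alpha}2-Q_L)}\prod_a\frac{\Upsilon(\alpha_a)}{\Upsilon(\frac{\bar\alpha}2-\alpha_a)} .
\end{multline*}
\end{theorema}

We take $(\alpha_a)=(\frac{2j_1}\gamma+\gamma,\frac{2j_2}\gamma+\gamma,\frac{2j_3}\gamma)$, so that $n=(\jj-1)/\gamma^2$. By \eqref{fourier} with $q=\jj-1$ and by \eqref{kernel},
$$\bbE|\sff(z_1)-\sff(z_2)|^{2-2\jj}=\frac{\Gamma(n)\mu^{-n}|z_1-z_2|^{2-2\jj}}{\gamma^2\,\sfl(\jj-1)}\,\bbE\Big[\Big(\int\prod_a|x-z_a|^{-2\gamma\alpha_a}M^h(\dd x)\Big)^{-n}\Big].$$
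We insert this and Theorem \ref{dozz} in \eqref{C0}. We have $d_a=\frac{j_a(1-j_a)}{\gamma^2}+\frac12+\frac{\gamma^2}4$ for $a=1,2$, $d_3=\frac{j_3(1-j_3)}{\gamma^2}+j_3$, and $2m_am_b=m_c^2-m_a^2-m_b^2$. Hence the powers of the distances in $\gamma\Theta C_0$ are those of Theorem \ref{three}. The remaining factor is
$$\frac{(\gamma/\pi)^{2n}\gamma^{2\jj-2}}{2\pi^2}\cdot\frac{\Upsilon'(0)\,\Upsilon(\frac{2j_1}\gamma+\gamma)\Upsilon(\frac{2j_2}\gamma+\gamma)\ \sfl(2j_3)\Upsilon(\frac{2j_3}\gamma)}{\sfl(\jj-1)\Upsilon(\frac{\jj-1}\gamma)\ \sfl(e_1)\Upsilon(\frac{e_1}\gamma)\ \sfl(e_2)\Upsilon(\frac{e_2}\gamma)\ \Upsilon(\frac{e_3}\gamma+\gamma)} .$$
The shift and reflection relations of $\Upsilon$ read
$$\gamma^{1-2x}\,\sfl(x)\Upsilon(x/\gamma)=\Upsilon(x/\gamma+\gamma)=\Upsilon((1-x)/\gamma).$$
They turn the second fraction into $\gamma^{4-2\jj}$ times the ratio of $\Upsilon$ functions in Theorem \ref{three}. The product is therefore $\mathcal C$.

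\end{document}
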